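\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\on}{\operatorname}
\newcommand{\R}{{\mathbf R}}
\newcommand{\C}{{\mathbf C}}
\newcommand{\BD}{{\mathbb D}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\Bun}{\on{Bun}}
\newcommand{\Coh}{\on{Coh}}
\newcommand{\Hom}{\on{Hom}}
\newcommand{\Ext}{\on{Ext}}
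\newcommand{\Inj}{\on{Inj}}
\newcommand{\Av}{\on{Av}}
\newcommand{\Aut}{\on{Aut}}
\newcommand{\Spr}{\on{Spr}}
\newcommand{\Sym}{\on{Sym}}
\newcommand{\IC}{\on{IC}}
\newcommand{\coker}{\on{coker}}
\newcommand{\Sing}{\on{SS}}
\newcommand{\ori}{{\mathrm{or}}}
\newcommand{\cHom}{{\mathcal Hom}}
\newcommand{\cEnd}{{\mathcal End}}
\newcommand{\ot}{\otimes}
\newcommand{\bt}{\boxtimes}
\newcommand{\wt}{\widetilde}
\newcommand{\sm}{\setminus}

\title{Klein Surfaces and Hecke Eigensheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the geometric Langlands correspondence for $GL_n$ and
irreducible local systems on real curves without real points, in every
genus. To each irreducible local system of rank $n$ on the Klein
surface of such a curve, we attach a nonzero cuspidal Hecke eigensheaf
with nilpotent singular support on the stack of real vector bundles.
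We show that every eigensheaf with this eigenvalue is a multiple of
it. This yields base change and automorphic induction for these
eigensheaves between a real curve and its complexification. In place
of perverse sheaves, the proof uses bounds on singular support which
hold once points are removed from the curve. For complex curves, it
gives a new proof of the theorem of Frenkel-Gaitsgory-Vilonen and
Gaitsgory.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

In this paper, we use microlocal sheaf theory to construct and
classify Hecke eigensheaves on moduli stacks of real vector bundles.
This establishes the real geometric Langlands correspondence for
irreducible local systems, in any rank and on any curve without real
points.

Let $X$ be such a curve. On the one hand, its vector bundles form a
real analytic stack. Modifying a bundle at a pair of conjugate points
defines Hecke functors on the constructible sheaves over this stack.
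On the other hand, the pairs of conjugate points form a closed surface
$S$, the Klein surface of $X$. Local systems on $S$ are the natural
candidates for the eigenvalues of the Hecke functors.

Ben-Zvi and Nadler proposed a Langlands correspondence between the two
sides. They did so first for the projective line with the antipodal
involution \cite[Section 3.2]{BN1}, where a tamely ramified version is
tied to the representations of real groups, and later for general
curves \cite[Section 4.9]{BN2}. They also proposed that the real and
complex theories are linked by a geometric form of base change
\cite[Section 3.3]{BN1}. The complex correspondence is now a theorem
\cite{GR}, and the antipodal projective line has been studied from
several directions \cite{BN2,Sch,C}. For real curves of positive
genus, we know of no earlier construction of cuspidal eigensheaves for
a nonabelian group.

Our main result is that every irreducible local system of rank $n$ on
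$S$ is the eigenvalue of a nonzero Hecke eigensheaf, unique up to
multiplicity. The known complex proofs rest on perverse sheaves or
$\mathcal D$-modules, and neither tool is available on the real moduli
stack. We give an argument which needs neither, and which treats real
and complex curves together. Our result concerns one parameter at a
time. We do not prove the conjectured equivalence of categories over
the whole stack of parameters, nor do we treat other groups or curves
with real points.

\medskip

Section~\ref{overview} states the results and explains the method, and
Section~\ref{applications} applies them to base change. In
Section~\ref{laumon section}, we carry Laumon's sheaf over to real
curves. Section~\ref{vanishing section} proves a vanishing theorem for
it. In Section~\ref{whittaker section}, we build an eigensheaf on the
stack of bundles with a section, and in Section~\ref{descent section}
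we show that it does not depend on the section.
Section~\ref{uniqueness section} proves uniqueness. The Appendix
collects the sheaf theory that we use.


\section{Overview}\label{overview}

\subsection{Real bundles and Hecke functors}
Throughout, $X$ is a smooth projective connected curve over $\R$ with
no real points. Its closed points form the surface $S=X(\C)/\sigma$,
where $\sigma$ is complex conjugation. If $X$ is geometrically
connected, then $S$ is non-orientable. Otherwise $X$ is a complex
curve regarded over $\R$, and $S$ is its Riemann surface. We write
$\ori$ for the orientation local system of $S$, and $\omega=\ori[2]$.
We write $\Omega$ for the canonical bundle of $X$, and abbreviate
$M\ot\Omega^i$ to $M\Omega^i$.

Let $\Bun_n$ be the stack of rank $n$ vector bundles on $X$. By a
sheaf on a stack, we mean a constructible complex of complex vector
spaces on its real points (see the Appendix). We write $F(y)$ for a
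stalk, and $\int_Y F$ for compactly supported cohomology.

For $1\le i\le n$, the Hecke functor $H^i$ takes sheaves on $\Bun_n$
to sheaves on $S\times\Bun_n$. It is given by pullback and direct
image along the correspondence of pairs $M\subset M'$ with
$M'/M\simeq\cO_x^{\oplus i}$, where $\cO_x$ is the skyscraper sheaf at
$x$. Thus
$$
H^iF(x,M)=\int_{M'\supset M,\; M'/M\simeq\cO_x^{\oplus i}}F(M').
$$
Put $H=H^1$. Its $d$-fold iterate $H^{(d)}F$ is a sheaf on
$S^d\times\Bun_n$, and is equivariant for the symmetric group
$\Sigma_d$.

\begin{defn}
Let $E$ be a local system of rank $n$ on $S$. A {\em Hecke eigensheaf}
with eigenvalue $E$ is a sheaf $F$ with an isomorphism
$h:HF\to E\bt F$ whose iterate $h^{(2)}:H^{(2)}F\to E\bt E\bt F$ is
$\Sigma_2$-equivariant. A morphism of eigensheaves is a morphism
commuting with $h$.
\end{defn}

As in the complex case \cite{FGV2}, it follows that every $h^{(d)}$ is
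$\Sigma_d$-equivariant, and that
\begin{equation}\label{all hecke}
H^iF\simeq(\Lambda^iE\ot\omega^{\ot i(i-1)/2})\bt F,\qquad 1\le i\le n.
\end{equation}
The power of $\omega$ corresponds to the usual power of $q$ in the
Satake isomorphism.

A sheaf $F$ on $\Bun_n$ is {\em cuspidal} if its integral over
$\Ext^1(M'',M')$ vanishes for all nonzero bundles $M',M''$ of total
rank $n$. Covectors at $M$ are Higgs fields $M\to M\Omega$. We call
$F$ {\em nilpotent} if its singular support consists of nilpotent
Higgs fields.

\begin{thm}\label{main}
Let $E$ be an irreducible local system of rank $n$ on $S$.
\begin{enumerate}
\item There is a nonzero Hecke eigensheaf $\Aut_E$ on $\Bun_n$ with
eigenvalue $E$. It is cuspidal and nilpotent.
\item The functor $V\mapsto V\ot\Aut_E$ is an equivalence from
finite-dimensional graded vector spaces to Hecke eigensheaves with
eigenvalue $E$.
\end{enumerate}
\end{thm}

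\subsection{The complex construction}
For complex curves, the existence of $\Aut_E$ is due to Drinfeld
\cite{Dr} for $n=2$, and to Frenkel-Gaitsgory-Vilonen \cite{FGV2} and
Gaitsgory \cite{G} in general. The starting point is a construction of
Laumon \cite{L}. From $E$ one obtains a sheaf $\cL_E$ on the stack of
torsion sheaves. A sequence of Fourier transforms turns it into a
sheaf $W(\cL_E)$ on the stack $\Bun'_n$ of bundles $M$ with a nonzero
map $s:\Omega^{n-1}\to M$. This imitates the passage from the Fourier
coefficients of a cusp form to the form itself.

The construction makes sense for real curves, with the Fourier-Sato
transform. The difficulty is to show that $W(\cL_E)$ descends to
$\Bun_n$. The argument of \cite{FGV2} uses that it is an irreducible
perverse sheaf. That in turn depends on the vanishing theorem of
\cite{G}, whose proof uses the perverse t-structure again.

\subsection{Removing points}
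Let $D\subset S$ be a nonempty finite set. Let $J$ be the open
embedding of the torsion sheaves whose support misses $D$, and put
$$
\cL_{E,D}=J_!J^*\cL_E,\qquad \cL_E^D=J_*J^*\cL_E.
$$
These are geometric forms of deleting Euler factors from an
$L$-function, a familiar device in converse theorems. Their merit for
us is that the nonproper direct images in the construction become
accessible to singular support estimates. The first such estimate
leads to the following.

\begin{thm}\label{vanishing}
Let $E$ be irreducible of rank $n$, let $0<m<n$, and let $D$ be
nonempty. There is $d_0$ such that
$$
\int_{\alpha\in\Inj(N,M)}\cL_{E,D}(\coker\alpha)=0
$$
for all bundles $N,M$ of rank $m$ with $\deg M-\deg N\ge d_0$.
\end{thm}

Here $\Inj(N,M)$ is the space of injective maps of sheaves. For
complex curves and empty $D$, the corresponding statement is the
theorem of \cite{G}; the case $m=1$ is due to Deligne (see \cite{Dr}).

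The second estimate shows that for sufficiently positive $M$, the
sheaf $W(\cL_{E,D})$ depends on $s$ only through its restriction to
$nD$. One may compare the classical fact that deleting the Fourier
coefficients of index divisible by $p$ from a modular form of level
one gives a form of level $p^2$. By Theorem~\ref{vanishing} and
duality, the same holds for $W(\cL_E^D)$.

Now take disjoint sets $D_1$ and $D_2$. The jets of $s$ along them are
independent, so the natural map $W(\cL_{E,D_1})\to W(\cL_E^{D_2})$
must factor through a sheaf which does not depend on $s$ at all. A
variant of this map, combined with the Hecke property, exhibits
$W(\cL_E)$ as a retract of such a sheaf.

\medskip

The two estimates (Propositions~\ref{kernel estimate}
and~\ref{shriek descent}) and the retraction (Theorem~\ref{retract})
are the main new steps. The idea of following singular supports
through the Fourier transforms goes back to Laumon.
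Lemmas~\ref{cuspidal kernel} and~\ref{clean} and
Section~\ref{whittaker section} adapt arguments of \cite{L,FGV2}.
Lemma~\ref{local constancy} is the argument of Nadler and Yun
\cite{NY}, and Lemma~\ref{wreath} uses symmetric groups in the spirit
of \cite{G}. Section~\ref{uniqueness section} follows the proof of
multiplicity one by Piatetski-Shapiro and Shalika \cite{Sh}, whose
Fourier expansion has geometric forms in \cite{G,Be}.


\section{Applications}\label{applications}

\subsection{Base change}
Suppose that $X$ is geometrically connected. Theorem~\ref{main}
applies both to $X$ and to $X_\C$, whose surface is the double cover
$X(\C)\to S$. Let $\cA_n(X)$ be the set of indecomposable eigensheaves
on $\Bun_n$ with irreducible eigenvalue, up to isomorphism and shift.
Define $\cA_n(X_\C)$ likewise.

Both sets carry an involution. On $\cA_n(X_\C)$, it is $\sigma^*$. On
$\cA_n(X)$, it is the tensor product with the rank one local system
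$\varepsilon$ of orientations of $R\Gamma(X,M)$. The following
geometric counterpart of cyclic base change \cite{AC} is the principle
of \cite[Section 3.3]{BN1} at the level of these eigensheaves.

\begin{corollary}
\begin{enumerate}
\item Let $F\in\cA_n(X)$ with $F\ne F\ot\varepsilon$. There is a
unique $\on{BC}(F)\in\cA_n(X_\C)$ whose eigenvalue is the pullback of
that of $F$. The image of $\on{BC}$ is the set of $\sigma$-invariant
elements, and its fibers are the pairs $\{F,F\ot\varepsilon\}$.
\item Elements of $\cA_n(X)$ with $F=F\ot\varepsilon$ exist only for
even $n$. Direct image of eigenvalues puts them in bijection with the
pairs $\{F',\sigma^*F'\}$ of distinct elements of $\cA_{n/2}(X_\C)$.
\end{enumerate}
\end{corollary}

\begin{proof}
By Theorem~\ref{main}, taking eigenvalues identifies each set with a
set of irreducible local systems. The involution $\sigma^*$ acts on
eigenvalues by pullback. If $M'/M\simeq\cO_x$, then
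$\varepsilon(M')=\varepsilon(M)\ot\ori(x)$, so tensoring with
$\varepsilon$ multiplies eigenvalues by $\ori$. The assertions are now
Clifford theory for the index two subgroup
$\pi_1(X(\C))\subset\pi_1(S)$.
\end{proof}

\subsection{The Klein bottle}
If $X$ has genus one, then $\cA_2(X_\C)$ is empty. But $S$ is a Klein
bottle, which has irreducible local systems of rank two. Thus there
are cuspidal eigensheaves on $\Bun_2$, all of the second kind above.
By \eqref{whittaker stalk} below, the stalk of $\Aut_E$ at an
extension of $\cO$ by $\cO$ is the compactly supported cohomology of
one open half-line if the extension is nonsplit, and of two if it is
split.


\section{Laumon's sheaf on a real curve}\label{laumon section}

In this section, we collect the local ingredients. Since $S$ is
locally a complex curve, they differ from their complex versions only
by orientation twists. Lengths and degrees will always count closed
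points of $X$.

\subsection{Torsion sheaves}\label{torsion}
Let $\cT^d$ be the stack of torsion sheaves of length $d$, with its
support map to $S^{(d)}$. Its cotangent space at $T$ is
$\Hom(T,T\Omega)$. Take a disjoint union of small discs in $S$, lift
it to $X(\C)$, and embed it in $\C$. The torsion sheaves supported
there form an open substack of $\mathfrak{gl}_d(\C)/GL_d(\C)$. We call
this the local model.

The stack of torsion sheaves with a complete flag maps to
$\cT^d\times_{S^{(d)}}S^d$. Let $\Spr^d$ be the direct image of the
constant sheaf. In the local model the map is small, so $\Spr^d$ is an
intermediate extension from the locus of distinct points. Hence it is
$\Sigma_d$-equivariant. It is the kernel of $H^{(d)}$, and this is the
source of the equivariance of that functor.

Suppose that $T$ is supported at one point and has Jordan type
$\lambda$. The total cohomology of the stalk of $\Spr^d$ at $T$ is
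induced from the trivial representation of the Young subgroup
$\Sigma_\lambda$ \cite{HS}. We need two consequences.
\begin{enumerate}
\item[(a)] If $T$ is generated by $m$ elements, the stalk does not
contain the sign character of $\Sigma_{m+1}$.
\item[(b)] The sign character of $\Sigma_d$ occurs only for
$T=\cO_x^{\oplus d}$, where it is the top cohomology of the flag
variety.
\end{enumerate}
By (b), restricting $h^{(i)}$ to the diagonal and taking the sign
component gives \eqref{all hecke}.

For a local system $E$ on $S$, let $\cL^d_E$ be the
$\Sigma_d$-invariants in the direct image of $\Spr^d\ot E^{\bt d}$ to
$\cT^d$. We often omit $d$. Let $\mathfrak p$ and $\mathfrak q$ send a
short exact sequence of torsion sheaves to its middle term and to its
two ends.

\begin{prop}\label{laumon}
Let $E$ have rank $n$.
\begin{enumerate}
\item We have $\BD\cL_E\simeq\cL_{E^*}$, and $\cL_E$ is invariant
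under $T\mapsto\mathcal Ext^1(T,\cO)$.
\item The sheaf $\cL_E^{d+e}$ is a direct summand of
$\mathfrak p_!\mathfrak q^*(\cL_E^d\bt\cL_E^e)$.
\item We have
$\mathfrak q_!\mathfrak p^*\cL_E^{d+e}\simeq\cL_E^d\bt\cL_E^e$.
\item Every $\theta\in\Sing(\cL_E)$ satisfies $\theta^n=0$.
\end{enumerate}
Parts (2) and (3), and the invariance in (1), also hold for
$\cL_{E,D}$.
\end{prop}

\begin{proof}
Part (1) holds because $\cL_E$ is an intermediate extension. Part (2)
is the inclusion of $\Sigma_{d+e}$-invariants in
$\Sigma_d\times\Sigma_e$-invariants. Part (3) is
\cite[Th\'eor\`eme 4.1]{L} for complex curves, so it holds in the
local model. Thus both sides are intermediate extensions from the
locus of distinct points, where they canonically agree.

For (4), work in the local model and trivialize $E$. Then $\cL_E$ is
the direct image of the constant sheaf from the stack of torsion
sheaves with an $n$-step filtration, where steps may be zero. This map
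is proper. A covector $\theta$ pulls back to zero exactly when it
lowers the filtration.

The last assertion follows since the support of an extension is the
union of the supports of its ends.
\end{proof}

\begin{lemma}\label{extensions}
Let $N$ and $M'$ be vector bundles and $M''$ a coherent sheaf. Let
$K\subset N$ be a subsheaf, with $K$ and $M'$ of equal rank $k$, and
$N/K$ and $M''$ of equal rank. Let $Y$ classify an extension
$0\to M'\to M\to M''\to0$ together with an injection $\alpha:N\to M$
such that $\alpha^{-1}(M')=K$. Then the direct image with compact
supports of $\cL_{E,D}(\coker\alpha)$ under
$$
Y\to\Inj(K,M')\times\Inj(N/K,M'')
$$
is a shift of the pullback of $\cL_{E,D}\bt\cL_{E\ot\ori^k,D}$.
\end{lemma}

\begin{proof}
The fiber over a pair of injections with cokernels $T',T''$ is a
torsor under $\Ext^1(T'',M')$. Taking $\coker\alpha$ maps it to the
stack of extensions of $T''$ by $T'$. The exact sequence
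$$
0\to\Hom(T'',T')\to\Ext^1(T'',K)\to\Ext^1(T'',M')\to\Ext^1(T'',T')\to0
$$
shows that this map is a torsor under the vector bundle
$\Ext^1(T'',K)$. A point of multiplicity $a$ in $T''$ contributes a
complex vector space of dimension $ka$. So the orientation sheaf of
the bundle is the symmetric power of $\ori^k$. Now apply
Proposition~\ref{laumon}(3).
\end{proof}

\subsection{Covectors}\label{covectors}
Let $\alpha:N\to M$ be an injection of bundles of equal rank, with
cokernel $T$. Deformations of $(N,M,\alpha)$ are governed by the
complex $\cEnd N\oplus\cEnd M\to\cHom(N,M)$. By Serre duality, the
cotangent space is $H^0(X,\cQ)$, where $\cQ$ is the cokernel of
\begin{equation}\label{Q}
\cHom(M,N)\Omega\to(\cEnd N\oplus\cEnd M)\Omega,\qquad
\eta\mapsto(\eta\alpha,\alpha\eta).
\end{equation}
A pair of Higgs fields $(\phi_N,\phi_M)$ represents the difference of
their pullbacks. The local pairs with $\phi_M\alpha=\alpha\phi_N$ give
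the subsheaf $\cEnd(T)\Omega\subset\cQ$, whose sections are the
covectors pulled back from $\cT^d$.

\begin{lemma}\label{local constancy}
Let $F$ be nilpotent on an open substack $U\subset\Bun_m$. Suppose
that all bundles containing $N$ with colength $e$ lie in $U$. Then
$H^{(e)}F$ is locally constant on $S^e\times\{N\}$.
\end{lemma}

\begin{proof}
The functor $H$ is a smooth pullback followed by a proper direct
image. So if $(\xi,\phi_N)$ lies in $\Sing(HF)$ at $(x,N)$, there is
$(M,\phi_M)\in\Sing(F)$ such that $(\phi_N,\phi_M)$ is the pullback of
$\xi$. This means that $\phi_M$ restricts to $\phi_N$ and acts on
$M/N$ by $\xi$. If $\phi_M$ is nilpotent, then so is $\phi_N$, and
$\xi=0$. Iterating, we find that near $S^e\times\{N\}$ the singular
support of $H^{(e)}F$ has no component along $S^e$.
\end{proof}


\section{The vanishing theorem}\label{vanishing section}

In this section, we prove Theorem~\ref{vanishing}, and deduce that
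eigensheaves with irreducible eigenvalue are cuspidal and nilpotent.

Fix a nonempty finite set $D$ and a local system $E$ of rank $n$. The
integrals in Theorem~\ref{vanishing} with $\deg M-\deg N=d$ are the
stalks of a sheaf $\cK^d=\cK^d_{E,D}$ on $\Bun_m\times\Bun_m$. It is
the kernel of the averaging functor
\begin{equation}\label{averaging}
\begin{aligned}
\Av^d_{E,D}F(N)&=\int_{M\supset N}\cL^d_{E,D}(M/N)\ot F(M)\\
&=\Big(\int_{(S\sm D)^d}E^{\bt d}\ot H^{(d)}F(-,N)\Big)^{\Sigma_d}.
\end{aligned}
\end{equation}

Let $U_b\subset\Bun_m$ be the open substack where the largest and
smallest Harder-Narasimhan slopes differ by at most $b$. It is
quasi-compact in each degree. Put $b_0=m\max(\deg\Omega,0)$. A bundle
outside $U_{b_0}$ splits as $M'\oplus M''$ with $M',M''\ne0$ and
$\Ext^1(M'',M')=0$. Hence cuspidal sheaves have zero stalks outside
$U_{b_0}$.

\subsection{Singular support of the kernel}

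\begin{prop}\label{kernel estimate}
Fix $m$ and $b$. For $d\gg0$, every $(\phi_N,\phi_M)\in\Sing(\cK^d)$
over $U_b\times U_b$ satisfies $\phi_N^n=0$ and $\phi_M^n=0$.
\end{prop}

\begin{proof}
For $d\gg0$, a comparison of slopes gives
\begin{equation}\label{no maps}
\Hom(M,N\Omega(D))=0,\qquad\Hom(M,N\Omega^n(nD))=0
\end{equation}
for all $N,M\in U_b$ with $\deg M-\deg N=d$. Fix the two degrees.
Choose a reduced divisor $Z$ disjoint from $D$. Take it so large that
maps among the bundles $N,M$ are determined by their restrictions to
$Z$, and that $\Ext^1(M,N\Omega^n(nD+nZ))=0$.

Let $B$ be the manifold of pairs $(N,M)$ with frames along $D+Z$, and
let $V\to B$ be the vector bundle with fibers $\Hom(N,M)$. By
\eqref{no maps}, the map $f(\alpha)=\alpha|_D$ is a submersion from
$V$ to a space of matrices. The pullback of $\cK^d$ to $B$ is the
direct image of a conic sheaf $\cG$ on $V$. This sheaf is the pullback
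of $\cL_E$ where $f(\alpha)$ is invertible, extended by zero.

Restriction to $Z$ embeds $V$ in a trivial bundle over $B$. So every
covector on $V$ is represented by a triple $(\phi_N,\phi_M,\eta)$.
Here $\phi_N,\phi_M$ are Higgs fields with simple poles along $D+Z$,
and $\eta$ is a simple polar part along $Z$ of a map $M\to N\Omega$.
We extend $\eta$ to a germ near $Z$ using local trivializations.

Suppose that $f(\alpha)$ is invertible. As in Section~\ref{covectors},
the cotangent space to the fiber of $f$ is $H^0(X,\cQ_Z(D))$, where
$\cQ_Z\supset\cQ$ is defined by allowing simple poles along $Z$ in the
target of \eqref{Q}. With the appropriate sign for $\eta$, the triple
restricts to the section given by $(\phi_N,\phi_M)$ away from $Z$, and
by $(\phi_N-\eta\alpha,\phi_M-\alpha\eta)$ near $Z$. Call the triple
{\em admissible} if this section is the pullback of some $\theta$ with
$\theta^n=0$.

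For an admissible triple, we have $\phi_M\alpha=\alpha\phi_N$.
Consider the rational map
$$
\gamma=\alpha^{-1}\phi_M^n=\phi_N^n\alpha^{-1}:M\dashrightarrow N\Omega^n.
$$
It is regular away from $D+Z$ since $\theta^n=0$, and it has poles of
order at most $n$ along $D$. Near $Z$, the field
$\phi'=\phi_M-\alpha\eta$ is regular and induces $\theta$, so
$\alpha^{-1}\phi'^n$ is regular. Moreover,
\begin{equation}\label{polar}
\gamma-\alpha^{-1}\phi'^n=\sum_{i=0}^{n-1}\phi_N^i\,\eta\,\phi'^{\,n-1-i}.
\end{equation}
Thus $\gamma$ lies in $\Hom(M,N\Omega^n(nD+nZ))$. These spaces form a
vector bundle over $B$. By \eqref{no maps}, taking polar parts along
$Z$ is injective on each of its fibers.

Now let $(\phi_N,\phi_M)\in\Sing(\cK^d)$. By (S2) of the Appendix, the
covector $(\phi_N,\phi_M,0)$ lies in $\Sing(\cG)$ at some point of
$V$. By Lemma~\ref{relative}(2), it is a limit of covectors with
admissible representatives. Triples surject onto covectors as vector
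bundles, so we may choose the representatives to converge to
$(\phi_N,\phi_M,0)$. Along this sequence $\eta\to0$. By \eqref{polar},
the polar part of $\gamma$ along $Z$ tends to zero, and hence so does
$\gamma$. Therefore $\phi_M^n=\alpha\gamma$ and
$\phi_N^n=\gamma\alpha$ tend to zero.
\end{proof}

\subsection{Two lemmas}

\begin{lemma}\label{cuspidal kernel}
Suppose that Theorem~\ref{vanishing} holds for $E$ and $E\ot\ori$ in
ranks less than $m$. Then for $d\gg0$, the sheaf $\cK^d$ on
$\Bun_m\times\Bun_m$ is cuspidal in each variable.
\end{lemma}

\begin{proof}
Fix $N,M',M''$, with $M'$ of rank $0<k<m$. Up to shift, the integral
of $\cK^d(N,-)$ over $\Ext^1(M'',M')$ is an integral over isomorphism
classes of pairs consisting of an extension $M$ and an injection
$\alpha:N\to M$. Stratify by the degree of $K=\alpha^{-1}(M')$, and
fix the subbundle $K\subset N$. By Lemma~\ref{extensions}, the
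remaining integral is a shift of
$$
\cK^{d'}_{E,D}(K,M')\ot\cK^{d''}_{E\ot\ori^k,D}(N/K,M''),\qquad d'+d''=d.
$$
For $d\gg0$, one of the factors vanishes. Passing to dual bundles
exchanges the two variables, by Proposition~\ref{laumon}(1).
\end{proof}

\begin{lemma}\label{wreath}
Let $E$ be irreducible of rank $n>m$. For $e\gg0$, the following
holds. Let $P$ be a $\Sigma_e$-equivariant local system on $S^e$ whose
stalks on the main diagonal do not contain the sign character of
$\Sigma_{m+1}$. Then
$$
\Big(\int_{(S\sm D)^e}E^{\bt e}\ot P\Big)^{\Sigma_e}=0.
$$
\end{lemma}

\begin{proof}
We may assume that $P$ is an irreducible representation of
$\pi_1(S)^e\rtimes\Sigma_e$. By Clifford theory, it is induced from
$\bt_i(P_i^{\bt e_i}\ot\rho_i)$. Here the $P_i$ are distinct
irreducible local systems, the $e_i>0$ add up to $e$, and $\rho_i$ is
an irreducible representation of $\Sigma_{e_i}$.

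There are at most $m$ indices $i$, since otherwise $P$ contains the
regular representation of a conjugate of $\Sigma_{m+1}$. So we may
assume $e_1\ge e/m>m$. Then $P_1$ has rank at most $m$, since
otherwise $P_1^{\ot e_1}$ contains that regular representation. The
Young diagram of $\rho_1$ has at most $m$ rows, since $P_1^{\ot e_1}$
contains the trivial representation.

The local systems $E$ and $P_1$ remain irreducible on the noncompact
surface $S\sm D$, and they have different ranks. Hence
$\int_{S\sm D}E\ot P_1$ is a vector space $V$ placed in degree one.
Its dimension is at most $mn\beta$, where $\beta$ is the first Betti
number of $S\sm D$. The complex in the statement has the tensor factor
$(V^{\ot e_1}\ot\on{sgn}\ot\rho_1)^{\Sigma_{e_1}}$. This vanishes
unless $\rho_1$ has at most $\dim V$ columns, which forces
$e_1\le m^2n\beta$. So any $e>\max(m^2,m^3n\beta)$ will do.
\end{proof}

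\subsection{Vanishing and cuspidality}

\begin{proof}[Proof of Theorem~\ref{vanishing}]
We use induction on $m$, for all irreducible $E$ of rank $n$ at once.
By Lemma~\ref{cuspidal kernel}, it suffices to treat
$N,M\in U_{b_0}$. Choose $e$ as in Lemma~\ref{wreath}, and put
$b=b_0+e$. Then $U_b$ contains every bundle that contains $N$ with
colength $e$.

For $d\gg0$, independently of $M$, the sheaf $F=\cK^d(-,M)$ is
nilpotent on $U_b$. This follows from
Proposition~\ref{kernel estimate} and Lemma~\ref{relative}(3). By
Lemma~\ref{local constancy}, the cohomology sheaves of
$H^{(e)}F(-,N)$ are equivariant local systems on $S^e$. They satisfy
the hypothesis of Lemma~\ref{wreath} by Section~\ref{torsion}(a). So
\eqref{averaging} gives $\Av^e_{E,D}F(N)=0$. By
Proposition~\ref{laumon}(2), this complex contains $\cK^{d+e}(N,M)$ as
a direct summand.
\end{proof}

\begin{corollary}\label{cuspidal}
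A Hecke eigensheaf $F$ on $\Bun_n$ with irreducible eigenvalue $E$ is
cuspidal and nilpotent.
\end{corollary}

\begin{proof}
Put $E'=E^*\ot\ori$. By \eqref{averaging},
$$
\Av^d_{E',D}F\simeq\Sym^d\Big(\int_{S\sm D}E'\ot E\Big)\ot F.
$$
The integral has nonzero cohomology in degree two, so $F[-2d]$ is a
direct summand of $\Av^d_{E',D}F$. For $d\gg0$, the latter is cuspidal
by Lemma~\ref{cuspidal kernel} with $m=n$. Hence $F$ is cuspidal, and
is extended by zero from $U_{b_0}$. Given $b\ge b_0$,
Proposition~\ref{kernel estimate} and Lemma~\ref{relative}(3) now show
that $\Av^d_{E',D}F$ is nilpotent on $U_b$ for $d\gg0$.
\end{proof}


\section{Whittaker sheaves}\label{whittaker section}

In this section, we construct an eigensheaf on the stack of bundles
with a section. The local system $E$ has rank $n$, but need not be
irreducible.

\subsection{Laumon's construction}
Put $L_m=\Omega^{m-1}$. Let $\Coh_m$ be the stack of coherent sheaves
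of generic rank $m$. Let $\cE_m$ be the stack of pairs
$(M_m,s_m:L_m\to M_m)$ over it, and let $j:\Coh'_m\to\cE_m$ be the
open substack where $s_m$ is injective. Passing to the cokernel gives
a smooth map $\tau$ from $\Coh'_1$ to the stack of torsion sheaves. It
also identifies $\Coh'_{m+1}$ with the stack $\cE_m^\vee$ of
extensions of $M_m$ by $L_{m+1}$.

Serre duality gives a pairing $\chi_m$ between $\cE_m$ and
$\cE_m^\vee$ over $\Coh_m$. Since scalars act on $M_m$, all sheaves on
these two stacks are conic and invariant under the antipode. So we
have fully faithful functors
$$
\Phi_m(G)=(j_!G)^\wedge
$$
from sheaves on $\Coh'_m$ to sheaves on $\Coh'_{m+1}$. For a sheaf
$\kappa$ on $\cT^d$, put
$$
W_m(\kappa)=\Phi_{m-1}\cdots\Phi_1(\tau^*\kappa).
$$

By a {\em Whittaker bundle} of rank $m$, we mean a bundle $N$ with a
flag $N_1\subset\dots\subset N_m=N$ and isomorphisms
$N_i/N_{i-1}\simeq L_{m+1-i}$. The subquotients $N_{i+1}/N_{i-1}$ have
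classes in $H^1(X,\Omega)$, and their traces form a vector
$\chi(N)\in\R^{m-1}$. Unwinding the definitions gives
\begin{equation}\label{whittaker stalk}
W_m(\kappa)(M,s)=\int_{N\subset M,\;\chi(N)\le0}\kappa(M/N).
\end{equation}
The integral is over Whittaker bundles in $M$ with $N_1$ given by $s$,
and the inequality is meant in each coordinate.

Let $\Bun'_n\subset\Coh'_n$ be the locus where $M$ is a vector bundle,
and let $\pi:\Bun'_n\to\Bun_n$ be the projection. We write $W(\kappa)$
for the restriction of $W_n(\kappa)$ to $\Bun'_n$. We grade $\Bun'_n$
by $d=\deg M-\sum_{i\le n}\deg L_i$, and write $G^d$ for the part of a
sheaf $G$ in degree $d$.

\subsection{The Casselman-Shalika formula}
Fix $(M,s)\in\Bun'_n$. For $y\in S$, the lattices in the fiber of $M$
over the local field at $y$ form a complex affine Grassmannian. Let
$t$ be a local coordinate. For
$\lambda=(\lambda_1\ge\dots\ge\lambda_n)$, let $\IC_\lambda$ be the
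intersection complex of the orbit of lattices spanned by
$t^{\lambda_i}e_i$, where $e_i$ is a local basis of $M$.

Let $y\mapsto\lambda(y)$ be finitely supported. Consider Whittaker
bundles $N$ with the same generic fiber as $M$, and with $N_1$ given
by $s$. We may evaluate $\bt_y\IC_{\lambda(y)}$ on them.

\begin{lemma}\label{CS}
The integral of $\bt_y\IC_{\lambda(y)}$ over the locus $\chi(N)\le0$
vanishes unless $\lambda_n(y)$ is the order of vanishing of $s$ at $y$
for every $y$.
\end{lemma}

\begin{proof}
We may fix the flag and the trivializations at the generic point. Then
$N$ ranges over a product of orbits $S_y$ of the upper unitriangular
groups over the local fields. The orbit $S_y$ is labeled by the orders
$\nu_1,\dots,\nu_n$ at $y$ of the maps $\on{gr}_iN\to\on{gr}_iM$, and
$\nu_1$ is the order of $s$. Take a split lattice as its base point.
The residues of the entries just above the diagonal define a map
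$\chi_y:S_y\to\C^{n-1}$, and
$$
\chi(N)=c+\sum_y\on{Tr}_{\C/\R}\chi_y
$$
for a constant $c$.

The sheaf $\cG_y=\chi_{y!}(\IC_{\lambda(y)}|_{S_y})$ is equivariant
for the torus $(\C^\times)^{n-1}$. We apply the geometric
Casselman-Shalika formula \cite[Theorem 1]{FGV1}, in the case
$\mu=-\nu$ and in its form for $\mathcal D$-modules. It says that the
stalk of the Fourier transform of $\cG_y$ at $(1,\dots,1)$ vanishes
unless $(\nu_1,\dots,\nu_n)=(\lambda_n(y),\dots,\lambda_1(y))$. For
monodromic regular holonomic modules, that transform agrees with the
Fourier-Sato transform \cite{Br}.

Suppose that $\nu_1\ne\lambda_n(y)$ for some $y$. By equivariance,
$\cG_y^\wedge$ is supported on the coordinate hyperplanes. The same is
then true for the transform of the direct image of $\cG_y$ to
$\R^{n-1}$. Our integral is a stalk of the convolution of all these
direct images with the constant sheaf on a closed orthant. The
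transform of that sheaf is extended by zero from an open orthant, so
the convolution vanishes.
\end{proof}

\subsection{The Hecke property}
A section of $M$ is also a section of any $M'\supset M$. So Hecke
functors and eigensheaves make sense on $\Bun'_n$, and $\pi^*$
commutes with the Hecke functors.

On $\Bun'_n$ we have $H=p_!q^*$. Here $q$ is proper, and $p$ is a
bundle of complex projective spaces with relative dualizing complex
$\omega^{\ot(n-1)}$. The right adjoint of $H$ is $R=q_*p^!$. Its
iterate $R^{(d)}$ also has kernel $\Spr^d$, up to a twist. The
adjunction between $H^{(d)}$ and $R^{(d)}$ comes from the self-duality
of $\Spr^d$. It is $\Sigma_d$-equivariant, since this can be checked
over distinct points.

Put $\cW^0=W(\cL_E^0)$, which does not depend on $E$, and put
$E'=E\ot\ori^{n-1}$. For $d\ge0$, define
\begin{equation}\label{W}
\cW_E^d=R^{(d)}(E^{\bt d}\bt\cW^0)^{\Sigma_d}\simeq W(\cL^d_{E'})[2(n-1)d].
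\end{equation}
The isomorphism follows from base change and the definition of
Laumon's sheaf. Put $\cW_E^d=0$ for $d<0$. The inclusion of invariants
$\cW_E^{d+1}\to R(E\bt\cW_E^d)$ is adjoint to a map
$h:H\cW_E^{d+1}\to E\bt\cW_E^d$.

\begin{thm}\label{hecke}
The map $h$ makes $\cW_E$ a Hecke eigensheaf on $\Bun'_n$ with
eigenvalue $E$. If $G$ is another such eigensheaf, every map
$G^0\to\cW^0$ extends uniquely to a map of eigensheaves $G\to\cW_E$.
\end{thm}

\begin{proof}
The map $h^{(2)}$ is equivariant, since it is adjoint to an inclusion
of invariants. We check that $h$ is an isomorphism at $(x,M,s)$. By
\eqref{whittaker stalk}, its stalk is obtained by integrating a map of
sheaves over the Whittaker bundles $N\subset M(x)$ with
$\chi(N)\le0$. Up to shifts and twists, this map has the form
$$
\int_{M'\supset M+N}\cL_{E'}(M'/N)\longrightarrow E'(x)\ot\cL_{E'}(M/N),
$$
where the target is zero unless $N\subset M$. Fix the divisor of
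$M'/N$, and let $a$ be its multiplicity at $x$. We then have a map of
sheaves on a product of affine Grassmannians, which is the identity in
the factors away from $x$.

Apply the geometric Satake equivalence \cite{MV} at $x$. Let $V$ be
the standard representation of $GL_n$, and put $A=E'(x)$. The Springer
sheaf corresponds to $V^{\ot a}$ with its permutation action, and
Laumon's sheaf to $\Sym^a(A\ot V)$ (compare \cite{FGKV}). The counit
$HR\to\on{id}$ is induced by the contraction $V^*\ot V\to\C$. So up to
a nonzero scalar, our map is differentiation
$$
V^*\ot\Sym^a(A\ot V)\to A\ot\Sym^{a-1}(A\ot V).
$$
It is surjective, because its transpose is multiplication by a generic
$n\times n$ matrix. For a partition $\mu$ of $a-1$ with at most $n$
rows, the rules of Cauchy and Pieri give the multiplicity space of
$V^\mu$ on either side as $A\ot A^\mu$. Hence the kernel is a sum of
representations $V^\lambda$ with $\lambda_n=-1$. Since $s$ is regular,
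Lemma~\ref{CS} shows that the cone of $h$ has zero stalk.

For the last assertion, use adjunction and \eqref{W}. Maps
$g^d:G^d\to\cW_E^d$ correspond bijectively to equivariant maps
$H^{(d)}G^d\to E^{\bt d}\bt\cW^0$, by
$g^d\mapsto h^{(d)}\circ H^{(d)}g^d$. For a map of eigensheaves, the
latter must be $(\on{id}\bt g^0)\circ h_G^{(d)}$. Conversely, define
$g^d$ by this rule. The two resulting maps $HG^{d+1}\to E\bt\cW_E^d$
have the same adjoint, namely $(\on{id}\bt g^0)\circ h_G^{(d+1)}$. So
they agree.
\end{proof}


\section{Descent}\label{descent section}

In this section, we show that $\cW_E$ descends to $\Bun_n$ when $E$ is
irreducible. We first prove descent up to a level structure for the
two sheaves obtained by removing points. Then we play them against
each other.

Let $\Coh^c_m\subset\Coh_m$ be the open substack of sheaves whose
nonzero torsion-free quotients all have slope at least $c$. This
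condition passes to quotients. Let $\Bun_n^c$ be the locus of vector
bundles in $\Coh^c_n$. We always take $c$ large in terms of $E$ and
$D$, independently of the degree. Then $\cE_m$ and $\cE_m^\vee$ are
dual vector bundles over $\Coh_m^c$ for $m\le n$. Over $\Bun_n^c$, we
have a surjection of vector bundles
$$
q_D:\cE_n\to\cE_{n,D},\qquad\Hom(L_n,M)\to\Hom(L_n,M|_{nD}).
$$

\subsection{Descent with level structure}

\begin{prop}\label{shriek descent}
Let $E$ have rank $n$, and let $D$ be nonempty. Over $\Bun_n^c$, the
sheaf $j_!W(\cL_{E,D})$ is a pullback along $q_D$.
\end{prop}

\begin{proof}
Trivialize $\Omega|_D$. Consider sheaves $M_m\in\Coh_m^c$ which are
locally free along $D$ and have a frame there. Let $\wt\cE_m$ and
$\wt\cE_m^\vee$ be the pullbacks of our two bundles to this stack. We
have a submersion $f(s_m)=s_m|_D$ from $\wt\cE_m$ to a vector space.
Let $\wt\cE_m^\circ$ be the open set where $s_m$ vanishes at no point
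of $D$. By \eqref{whittaker stalk}, the pullback $\cG_m$ of
$j_!W_m(\cL_{E,D})$ to $\wt\cE_m$ is extended by zero from
$\wt\cE_m^\circ$.

At a point of $\wt\cE_m^\circ$, put $M_{m-1}=\coker s_m$. The tangent
space to the fiber of $f$ is $\Ext^1(M_{m-1},M_m(-D))$. So a covector
restricts on this fiber to a map
$$
\psi_m:M_m\to M_{m-1}\Omega(D).
$$
We define {\em good} maps by induction. The map $\psi_1$ is good if it
kills $s_1$ and induces a map $\theta$ on $\coker s_1$ with
$\theta^n=0$. The map $\psi_{m+1}$ is good if $\psi_{m+1}s_{m+1}$ is a
regular map $s_m:L_m\to M_m$ vanishing at no point of $D$, and the
induced map $\psi_m$ is good. Let $\Lambda_m$ be the closure in
$T^*\wt\cE_m$ of the set of covectors with good restriction. It is
conic, and is stable under adding covectors pulled back along $f$.

\smallskip
{\em Step 1: we have $\Sing(\cG_m)\subset\Lambda_m$.} By
Lemma~\ref{relative}(2), it suffices to check this over
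$\wt\cE_m^\circ$. For $m=1$, it is Proposition~\ref{laumon}(4).

Suppose that it holds for $m$. Locally on $\wt\cE_{m+1}^\circ$, we may
select at each point of $D$ some $m$ of the frame vectors which give a
frame of $M_m$. This defines a submersion $g$ to $\wt\cE_m^\vee$,
which remains a submersion on each fiber of $f$. We have
$\cG_{m+1}=g^*\cG_m^\wedge$. Let $\zeta$ be a covector at $(M_m,s_m)$
with good restriction, and let $\zeta^\wedge$ be its transform as in
(S3) of the Appendix. It suffices to show that the restriction
$\psi_{m+1}$ of $g^*\zeta^\wedge$ is good.

Consider the stack of framed triples $(M_{m+1},s_{m+1},s_m)$ in which
both sections have fixed values along $D$. By (S3), its tangent
vectors $u$ satisfy
\begin{equation}\label{legendre}
\langle\psi_{m+1},u\rangle=\langle\zeta,\bar u\rangle-d\chi_m(u),
\end{equation}
where $\bar u$ is the induced deformation of $(M_m,s_m)$. First take
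$u$ in $\Ext^1(M_m,L_{m+1}(-D))$, so that $\bar u=0$. By Serre
duality, \eqref{legendre} gives $\psi_{m+1}s_{m+1}=-s_m$. Hence
$\psi_{m+1}$ induces a map $\psi_m$.

For general $u$, the left side of \eqref{legendre} is the trace of
$\psi_{m+1}u\in\Ext^1(M_m,M_m\Omega)$. Since $u$ deforms $s_m$ as
well, this is an endomorphism of the filtered object $L_m\subset M_m$,
and its trace is the sum of the traces on the two graded pieces. On
$L_m$, we get minus the variation of the class of the extension of
$L_m$ by $L_{m+1}$, which is $-d\chi_m(u)$. On $M_{m-1}$, we get
$\langle\psi_m,\bar u\rangle$. Every tangent vector to the fiber of
$f$ occurs as some $\bar u$. So $\psi_m$ is the restriction of
$\zeta$, and $\psi_{m+1}$ is good.

\smallskip
{\em Step 2: if $M=M_n$ is a vector bundle, a good $\psi_n$ lifts to a
map $M\to M\Omega(nD)$.} The sections $s_n,\dots,s_1$ define a
Whittaker bundle $N\subset M$. Write $s=s_n$, and let
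$\ell:N\to N/N_{n-1}=\cO$ be the projection. Locally on $X$, we can
lift $\psi_n$ to $\phi:M\to M\Omega(D)$. Goodness gives
$$
\phi^n(M)\subset N\Omega^n(nD),\qquad
\ell\phi^is=0\quad(i<n-1),\qquad\ell\phi^{n-1}s=1.
$$
Thus $\phi-s\ell\phi^n$ is a local lift with values in $M\Omega(nD)$.
Any other choice of $\phi$ has the form $\phi+s\xi$, and at the
generic point
$$
\ell(\phi+s\xi)^n-\ell\phi^n=\sum_{i=0}^{n-1}\ell\phi^is\,\xi\,(\phi+s\xi)^{n-1-i}=\xi.
$$
So $\phi-s\ell\phi^n$ does not depend on the choice, and these lifts
glue.

\smallskip
The obstruction to such a lift lies in $\Ext^1(M,L_n\Omega(nD))$.
Under Serre duality, it is the restriction of the covector $\psi_n$ to
$\Hom(L_n,M(-nD))=\ker q_D$. Hence $\Lambda_n$ annihilates $\ker q_D$
over $\Bun_n^c$, and (S1) of the Appendix applies.
\end{proof}

\subsection{Cleanness}
From now on, $E$ is irreducible of rank $n$.

\begin{lemma}\label{clean}
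Let $m<n$ and $G=W_m(\cL_{E,D})$. Then $j_!G\to j_*G$ is an
isomorphism over $\Coh_m^c$.
\end{lemma}

\begin{proof}
Suppose that the cone has a nonzero stalk at $(M,s)$, with the length
$l$ of the torsion of $M$ as small as possible. The map $s$ is not
injective, so it lands in the torsion.

Consider the stack of triples $(C,T,t)$, where $C\in\Coh_m^c$ is a
vector bundle, $T\in\cT^l$, and $t:L_m\to T$. Let $\cV$ classify in
addition an extension $0\to C\to M\to T\to0$ and a lift $s$ of $t$.
The projection $\rho$ from $\cV$ to the stack of triples is a vector
bundle, with fibers $\Ext^1(\on{cone}(t),C)$. Sheaves on it are conic,
since scalars act on $C$. The map $\cV\to\cE_m$ is smooth because
$\Ext^1(C,T)=0$, and our point is in the image of the zero section
$i$. We pull everything back to $\cV$.

Away from the zero section, either $M$ has less torsion or $s$ is
injective. So the cone is supported on the zero section, and it
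suffices to show that $\rho_!$ kills it. We have
$\rho_!j_*G=i^!j_*G=0$.

By \eqref{whittaker stalk}, the stalk of $\rho_!j_!G$ at $(C,T,t)$ is
an integral over extensions $M$ and Whittaker bundles $N\subset M$.
Fix $N$ and the induced map $N\to T$, with kernel $K$. This fixes
$\chi(N)$. By Lemma~\ref{extensions}, the remaining integral has the
tensor factor $\cK^d_{E,D}(K,C)$, where
$$
d=\deg C-\deg K\ge mc-\sum_{i\le m}\deg L_i.
$$
For large $c$, it vanishes by Theorem~\ref{vanishing}. This is a
contradiction.
\end{proof}

\begin{corollary}\label{star descent}
Over $\Bun_n^c$, the sheaf $j_*W(\cL_E^D)$ is a pullback along $q_D$.
\end{corollary}

\begin{proof}
We have $\cL_E^D=\BD\cL_{E^*,D}$. We claim that for $m\le n$, the
sheaves $W_m(\cL_E^D)$ and $\BD W_m(\cL_{E^*,D})$ agree over
$\Coh_m^c$, up to a shift and a rank one local system pulled back from
$\Coh_m$.

This is clear for $m=1$. By Lemma~\ref{clean}, duality commutes with
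each $j_!$ in the construction. It commutes with the Fourier transform
up to a shift and the orientation sheaf of $\cE_m$. The latter is the
orientation sheaf of $R\Hom(L_m,M_m)$. By multiplicativity in exact
sequences, it agrees with that of $R\Hom(L_m,M_{m+1})$ on
$\Coh'_{m+1}$. So it passes through all the later transforms, and the
claim follows by induction. Now dualize
Proposition~\ref{shriek descent} for $E^*$.
\end{proof}

\subsection{Removing the level structure}

\begin{thm}\label{retract}
Over any quasi-compact open substack $U\subset\Bun_n$, the sheaf
$\cW_E$ is a retract of a pullback along $\pi$.
\end{thm}

\begin{proof}
Fix a degree $d\ge0$ and a point $z\in S$. Let $\iota$ be the map
$(M,s)\mapsto(M(z),s)$ of $\Bun'_n$. Then $\iota^*$ is the Hecke
functor $H^n$ at $z$. Put $\kappa=\cL^{d+nk}_{E'}$. By
Theorem~\ref{hecke}, \eqref{all hecke} and \eqref{W}, the sheaf
$\cW_E^d$ is a shift of $(\iota^k)^*W(\kappa)$ for every $k\ge0$.

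Choose disjoint sets $D_1,D_2\subset S\sm\{z\}$, each with more than
$d$ points. Let $J_i$ be the open embedding of the torsion sheaves
whose support does not contain all of $D_i$. We have maps
\begin{equation}\label{two maps}
\kappa_1=J_{1!}J_1^*\kappa\longrightarrow\kappa\longrightarrow
J_{2*}J_2^*\kappa=\kappa_2.
\end{equation}
Choose $c$ large for $E'$ and for all nonempty subsets of
$D_1\cup D_2$. Then choose $k$ such that $M(kz)\in\Bun_n^c$ for all
$M\in U$.

We first claim that $(\iota^k)^*W$ inverts both maps in
\eqref{two maps}. Their cones are supported on sheaves $T$ whose
support contains $D_1$ or $D_2$. Such a sheaf has length less than
$nk$ at $z$. Evaluate a cone on $M(kz)/N$, and fix the divisor of this
quotient. The result is a finite extension of shifts of sheaves
$\bt_y\IC_{\lambda(y)}$ with $\sum_i\lambda_i(z)<nk$, and so with
$\lambda_n(z)<k$. But $s$ vanishes to order at least $k$ at $z$ as a
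section of $M(kz)$. The claim follows from Lemma~\ref{CS}.

It remains to show that $W(\kappa_1)\to W(\kappa_2)$ factors through a
pullback from $\Bun_n^c$. By Mayer-Vietoris, $\kappa_1$ is a finite
extension of shifts of the sheaves $\cL_{E',D}$ for nonempty
$D\subset D_1$. Likewise, $\kappa_2$ is built from the sheaves
$\cL_{E'}^D$ for nonempty $D\subset D_2$. Write $q_i=q_{D_i}$. The
functor $q_i^*$ is fully faithful, so its image is closed under
extensions. By Proposition~\ref{shriek descent} and
Corollary~\ref{star descent}, there are sheaves $G_1,G_2$ with
$$
j_!W(\kappa_1)=q_1^*G_1,\qquad j_*W(\kappa_2)=q_2^*G_2.
$$
Our map extends to a map $q_1^*G_1\to q_2^*G_2$. By adjunction, it
factors through $q_1^*q_{1*}q_2^*G_2$.

Let $\rho_i:\cE_{n,D_i}\to\Bun_n^c$ be the projections. Since $D_1$
and $D_2$ are disjoint, the map
$(q_1,q_2):\cE_n\to\cE_{n,D_1}\oplus\cE_{n,D_2}$ is a surjection of
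vector bundles. Homotopy invariance and smooth base change give
$$
q_{1*}q_2^*G_2\simeq\rho_1^*\rho_{2*}G_2.
$$
So $q_1^*q_{1*}q_2^*G_2$ is a pullback from $\Bun_n^c$.
\end{proof}

\begin{prop}\label{descend}
The functor $\pi^*$ from eigensheaves on $\Bun_n$ to eigensheaves on
$\Bun'_n$ is fully faithful. Its image contains $\cW_E$.
\end{prop}

\begin{proof}
Let $G$ be an eigensheaf on $\Bun'_n$. By \eqref{all hecke}, we have
$\iota^*G\simeq\delta\ot G$, where $\delta$ is the stalk of
$\det E\ot\omega^{\ot n(n-1)/2}$ at $z$. This is an isomorphism of
eigensheaves, by the equivariance of $h^{(n+1)}$. (The commutation of
$H$ with $\iota^*$ given by the symmetric group is the evident one.
Both are isomorphisms of rank one kernels, and they agree away from
$z$.) Put $\pi_k(M,s)=M(-kz)$ and $G_k=\delta^{-k}\ot G$. Then
$\pi_{k+1}\iota=\pi_k$ and $\iota^*G_{k+1}\simeq G_k$. If $G=\pi^*F$,
then $G_k\simeq\pi_k^*F$ compatibly with these isomorphisms.

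Let $U$ be a quasi-compact open substack of $\Bun_n$. For $k\gg0$, the
map $\pi_k$ over $U$ is the complement of the zero section in a vector
bundle, whose rank tends to infinity with $k$. Hence on complexes with
cohomology in a fixed range of degrees, $\pi_k^*$ is fully faithful
for $k\gg0$. A map of eigensheaves $\pi^*F\to\pi^*F'$ gives compatible
maps $\pi_k^*F\to\pi_k^*F'$. So it comes from a unique map of
eigensheaves $F\to F'$.

Now take $G=\cW_E$. By Theorem~\ref{retract}, over $U$ each $G_k$ is a
retract of a pullback along $\pi_k$. In particular, it is locally
constant on the fibers. For $k\gg0$, these are connected and meet the
image of $\iota$. So the cohomology of $G_k$ lies in a range of
degrees independent of $k$. Truncate the pullback to this range, and
descend the idempotent by full faithfulness. This gives a unique sheaf
$F_U$ with compatible isomorphisms $G_k\simeq\pi_k^*F_U$. The sheaves
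$F_U$ glue to a sheaf $F$ with $\pi^*F\simeq G$. By full faithfulness
again, the isomorphism $h$ and its equivariance descend to $F$.
\end{proof}

We define $\Aut_E$ to be the eigensheaf with
$\pi^*\Aut_E\simeq\cW_E$.


\section{Multiplicity one}\label{uniqueness section}

In this section, we recover an eigensheaf from its first Whittaker
coefficient, and complete the proof of Theorem~\ref{main}.

Call a sheaf $G$ on $\Bun'_n$ cuspidal if its integral over
$\Ext^1(M'',M')$ vanishes for all $(M',s)\in\Bun'_k$ and
$M''\in\Bun_{n-k}$ with $0<k<n$. Pullbacks of cuspidal sheaves along
$\pi$ have this property, and it is stable under cones.

\begin{lemma}\label{expansion}
Let $G$ be cuspidal, and extend it by zero to $\Coh'_n$. Then
$G\simeq\Phi_{n-1}\cdots\Phi_1(G_1)$ for a sheaf $G_1$ on $\Coh'_1$.
Up to shift, the stalk $G_1(M_1,s_1)$ is the integral of $G$ over the
stack of the following data: a bundle $M$, a Whittaker bundle
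$N\subset M$ with $\chi(N)\ge0$, and an isomorphism
$M/N_{n-1}\simeq M_1$ compatible with the sections.
\end{lemma}

\begin{proof}
Put $G_n=G$, and let $G_m$ be the restriction to $\Coh'_m$ of the
inverse Fourier transform of $G_{m+1}$. The formula for the stalks of
$G_1$ is then immediate. We must show that each inverse transform
vanishes at $(M_m,s_m)$ when $s_m$ lands in the torsion $T$ of $M_m$.

This stalk is an integral of $G$ over iterated extensions $M$ of $M_m$
by $L_{m+1},\dots,L_n$, subject to $\chi_m,\dots,\chi_{n-1}\ge0$. Put
$M''=M_m/T$ and $M'=\ker(M\to M'')$. The inequalities depend only on
the iterated extension $M'$ of $T$, which we fix. We may assume that
$M'$ is a vector bundle, since otherwise the integrand is zero. As
$\Ext^1(M'',T)=0$, the remaining choices form a vector space, modulo a
vector group, which surjects linearly onto $\Ext^1(M'',M')$. So the
integral vanishes by cuspidality.
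\end{proof}

\begin{lemma}\label{recursion}
Let $G$ be a cuspidal sheaf on $\Bun'_n$ in degree $d>0$. If $HG=0$,
then $G=0$.
\end{lemma}

\begin{proof}
Let $\nu=(\nu_1,\dots,\nu_n)$ be a tuple of effective divisors. Let
$\cB_\nu$ be the stack of bundles $M$ with a complete flag and
isomorphisms $\on{gr}_iM\simeq L_{n+1-i}(\nu_i)$. It maps to
$\Bun'_n$, and $\cB_0$ is the stack of Whittaker bundles. Call $\nu$
dominant if $\nu_1\le\dots\le\nu_n$. In that case $\chi$ is defined on
$\cB_\nu$, by means of the maps
$H^1(\Omega(\nu_i-\nu_{i+1}))\to H^1(\Omega)$. Call a tuple of total
degree $d$ {\em negligible} if it is not dominant, or if the integral
of $G$ over $\{\chi\ge c\}\subset\cB_\nu$ vanishes for all
$c\in\R^{n-1}$.

We will use the following observation twice. Let $\cY$ classify a
point $M$ of $\cB_\nu$ together with data on a fixed finite subscheme
of $X$. Suppose that these data include a subsheaf $N\subset M$ of a
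fixed dominant type. Thus $\cY\to\cB_\nu$ is the bundle associated
with a variety $Y$, acted on by the unipotent group $\Gamma$ of jets
of automorphisms of the flagged bundle. We claim that if $\nu$ is
negligible, then the integral of $G$ over
$\{\chi(N)\ge c\}\subset\cY$ vanishes.

Suppose first that $\nu_i$ exceeds $\nu_{i+1}$ at a point $y$. Then
$\Gamma$ contains the elementary matrices whose $(i,i+1)$ entry is a
real multiple of $dt/t$ at $y$. They translate one coordinate of
$\chi(N)$ and fix the others. A closed half-line has no compactly
supported cohomology, so the integral over each fiber $Y$ vanishes.
Suppose next that $\nu$ is dominant. Then $\chi(N)-\chi(M)$ is a sum
of residues, and so is a function on $Y/\Gamma$. The fibers of
$\cY\to Y/\Gamma$ are $\Gamma$-torsors over $\cB_\nu$, and the
integral over each of them vanishes. This proves the claim.

We now show that every $\nu$ of total degree $d$ is negligible, by
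induction on $\sum_ii\deg\nu_i$. Let $\nu$ be dominant. Choose $x$ in
the support of $\nu_n$, and suppose that it lies in exactly $k$ of the
divisors. Put $e_0=(0,\dots,0,1,\dots,1)$, with $k$ ones. Then
$\nu'=\nu-e_0x$ is effective and dominant.

We have $H^kG=0$ by Section~\ref{torsion}(b). Integrate this sheaf,
taken at $x$, over $\{\chi\ge c\}\subset\cB_{\nu'}$. The result is an
integral of $G$ over pairs $N\subset M$ with $N\in\cB_{\nu'}$.
Stratify by the type $\nu'+ex$ of $M$, where $e$ is a permutation of
$e_0$. For $e\ne e_0$, the stratum contributes nothing, by induction
and the observation. For $e=e_0$, the subsheaf $N$ is determined by
$M$, and $\chi(N)=\chi(M)$. So this stratum is
$\{\chi\ge c\}\subset\cB_\nu$, and $\nu$ is negligible.

Finally, stratify the integral in Lemma~\ref{expansion} by the type of
$M$. Only finitely many types occur, and the observation applies to
each stratum. So $G_1=0$, and hence $G=0$.
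\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The stack $\Coh'_1$ is empty in negative degrees, and is a point in
degree zero. By \eqref{whittaker stalk}, the sheaf
$\Phi_{n-1}\cdots\Phi_1(\C)$ obtained from this point is the extension
by zero of $\cW^0$. Since the $\Phi_m$ are fully faithful, so is
$V\mapsto V\ot\cW^0$. In particular $\Aut_E\ne0$, and part (1) follows
from Corollary~\ref{cuspidal}. By Theorem~\ref{hecke} and
Proposition~\ref{descend}, the functor in part (2) is fully faithful.

Let $F$ be an eigensheaf with eigenvalue $E$, and put $G=\pi^*F$. Both
$G$ and $\cW_E$ are cuspidal, by Corollary~\ref{cuspidal}. By
Lemma~\ref{expansion}, we have $G^d=0$ for $d<0$, and
$G^0\simeq V\ot\cW^0$ for some $V$. By Theorem~\ref{hecke}, this
isomorphism extends to a map of eigensheaves $g:G\to V\ot\cW_E$.

Suppose that $d>0$ and that $g^{d-1}$ is an isomorphism. Then the cone
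of $g^d$ is cuspidal and is killed by $H$, so it vanishes by
Lemma~\ref{recursion}. Thus $g$ is an isomorphism, and
$F\simeq V\ot\Aut_E$ by Proposition~\ref{descend}.
\end{proof}


\section{Appendix: sheaves on real stacks}\label{appendix}

\subsection{Basic terminology}
Our stacks are locally quotients $Y/GL_r$ of quasi-projective schemes
over $\R$. By Hilbert's Theorem 90, the groupoid of real points is
then $Y(\R)/GL_r(\R)$. A sheaf on such a quotient is an object of the
bounded equivariant derived category \cite{BL} with semialgebraically
constructible cohomology. On a stack which is not quasi-compact,
sheaves and their morphisms are compatible systems over quasi-compact
open substacks.

We use the six operations and base change freely. In particular, an
integral vanishes if the integrals over the fibers of some map vanish.
Direct images preserve our class of sheaves for maps of finite type
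whose relative stabilizers are unipotent. In the remaining cases, they
are computed by the Borel construction. On a smooth stack, we write
$\BD=R\cHom(-,\C)$. Statements about covectors on stacks are to be
read on smooth charts.

\subsection{The Fourier-Sato transform}
Let $G$ be a conic sheaf on a real vector bundle $\rho:V\to B$, with
zero section $i$. Then $\rho_!G=i^!G$. The Fourier-Sato transform
$G^\wedge$ is the sheaf on $V^*$ with stalks
$$
G^\wedge(\xi)=\int_{\langle v,\xi\rangle\le0}G(v).
$$
We use the following facts from \cite[Section 3.7]{KS}. The transform
is an equivalence. Up to a shift and the orientation sheaf of $V$, its
inverse is given by the opposite inequality. It commutes with $\BD$ up
to the same twists and the antipode. It takes direct image with
compact supports along a linear map to pullback along the transpose,
and it takes convolution to tensor product. It takes the constant
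sheaf on a closed orthant to the extension by zero of the constant
sheaf on an open orthant.

Given a map of vector bundles $V'\to V$, the transform matches sheaves
which are constant along $V'$ with sheaves supported on the kernel of
$V^*\to V'^*$. Locally on $\Coh_m$, the stack $\cE_m^\vee$ has the
form $V/V'$, and $\cE_m$ is this kernel. So the transform is an
equivalence between sheaves on $\cE_m$ and on $\cE_m^\vee$ over all of
$\Coh_m$.

\subsection{Singular support}
Besides the standard bounds for proper direct images and smooth
pullbacks, we use three facts from \cite[Sections 5.4, 5.5]{KS}.
\begin{enumerate}
\item[(S1)] If $\Sing(G)$ annihilates the fibers of a submersion, then
$G$ is locally constant on them. If the submersion is a surjection of
vector bundles, then $G$ is a pullback along it.
\item[(S2)] If $G$ is conic and $\beta\in\Sing(\rho_!G)$, then
$\rho^*\beta\in\Sing(G)$ at some point of the fiber.
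\item[(S3)] If $G$ is conic, the canonical isomorphism
$\zeta\mapsto\zeta^\wedge$ from $T^*V$ to $T^*V^*$ takes $\Sing(G)$ to
$\Sing(G^\wedge)$. It is characterized by the equation
$\zeta^\wedge=\zeta-d\langle v,\xi\rangle$ on $V\times_BV^*$.
\end{enumerate}

\begin{lemma}\label{relative}
Let $f:Y\to Z$ be a submersion. Let $\Lambda\subset T^*Y$ be closed,
conic, and stable under adding covectors pulled back from $Z$.
\begin{enumerate}
\item The condition $\Sing(G)\subset\Lambda$ is stable under filtered
colimits, and under tensor product with pullbacks from $Z$.
\item Let $j$ be the embedding of the preimage of an open
semialgebraic set $Z^\circ\subset Z$. If a sheaf $G$ on this preimage
has singular support in $\Lambda$, then so does $j_!G$.
\item Suppose that $Y=Y'\times Z$ and $\Lambda=\Lambda'\times T^*Z$,
where $Z$ may be a stack. If $\Sing(G)\subset\Lambda$, then the
transform with kernel $G$ of any sheaf on $Z$ has singular support in
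$\Lambda'$. So does the restriction of $G$ to any $Y'\times\{z\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from \cite[Exercise V.7 and Corollary 6.4.5]{KS},
since the limiting sum of $\Lambda$ and $f^*T^*Z$ lies in $\Lambda$.
For (2), exhaust $Z^\circ$ by relatively compact open sets $Z_k$. Then
$j_!G$ is the colimit of the sheaves $G\ot f^*\C_{Z_k}$, whose
supports are closed in $Y$.

For (3), suppose first that $Z$ is a manifold. By (1) and the same
exhaustion, we reduce to a direct image which is proper on the
support. Restriction is the transform of a skyscraper sheaf. If $Z$ is
a stack, a sheaf on $Z$ is a colimit of direct images from the
manifolds of the Borel construction, and we apply (1) again.
\end{proof}


\end{document}
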